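\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\caA}{{\mathcal A}}
\newcommand{\caC}{{\mathcal C}}
\newcommand{\caO}{{\mathcal O}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\CC}{{\mathbf C}}
\newcommand{\SH}{\mathsf{SH}}
\newcommand{\MGL}{\mathsf{MGL}}
\newcommand{\MZ}{\mathsf{M}\mathbb{Z}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\holim}{\mathrm{holim}}
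\newcommand{\colim}{\mathrm{colim}}

\title{The motivic Segal conjecture for abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the motivic Segal conjecture for finite abelian $\ell$-groups over
finite dimensional Noetherian bases which contain $1/\ell$ and enough roots of unity.
We also show that the conjecture is false in general: over the real numbers it holds
for an abelian $2$-group only if the group is elementary abelian.
Both results are read off from the slice tower, whose layers are controlled by the
Hopkins-Morel isomorphism and which converges for reasons of connectivity.
\end{abstract}

\section{Introduction}

Segal's conjecture describes the stable cohomotopy of the classifying space of a finite
group $G$. For an $\ell$-group it says that the canonical map from the fixed points of the
$G$-equivariant sphere spectrum to the dual of $BG_+$ is an $\ell$-adic equivalence.
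It was proved by Carlsson \cite{carlsson}, who reduced it to the elementary abelian case
settled in \cite{agm}.

Both sides have counterparts in the stable motivic homotopy category $\SH(S)$ of a scheme
on which the order of $G$ is invertible. The equivariant category of \cite{hoyois.six} and
the geometric classifying space $BG$ of Morel-Voevodsky and Totaro give a map
$$\gamma_G \colon \one^G \to D(BG_+),$$
and Gepner and Heller showed that its source splits as it does in topology \cite{gh}.
The motivic Segal conjecture for an $\ell$-group $G$ asserts that $\gamma_G$ becomes an
isomorphism after completion at $\ell$ and the Hopf map $\eta$.
To our knowledge it has so far been established only for groups of order $\ell$.
Gregersen and Rognes \cite{gr} prove it for $\mu_\ell$, on bigraded homotopy groups, when $S$
is essentially smooth over a field or a Dedekind domain. They use a motivic Singer
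construction and a variant of the Adams spectral sequence.

Our approach is taken from Spitzweck's computation of algebraic cobordism over Dedekind
domains \cite{spitzweck.mixed}. There the Hopkins-Morel isomorphism determines the slices of
$\MGL$, a connectivity estimate shows that the slice tower converges, and facts about motivic
cohomology can then be passed up the tower. We apply these steps, modulo $\eta$, to whole
inverse systems of Thom spectra over $BG$. Over a ring of cyclotomic integers their slices
are constant complexes. So their limit is determined over every base by one algebraic
computation (Proposition \ref{criterion}).

This yields the conjecture for every finite abelian $\ell$-group $G$, provided that $S$ contains
a primitive root of unity of order the exponent of $G$ (Theorem \ref{main}).
For elementary abelian groups no roots of unity are needed (Corollary \ref{transfer}).
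We obtain an isomorphism in $\SH(S)$, and $S$ may be singular.
The induction on $G$ follows Carlsson. For odd $\ell$ the algebraic input is the theorem of
Adams, Gunawardena and Miller. For $\ell=2$ we need its analogue for a different Hopf algebra,
which we prove in section \ref{algebra} by passing to finite subalgebras, an idea that goes
back to \cite{ldma}.

The hypothesis on roots of unity cannot be dropped. Over $\bR$ the conjecture fails for
$\bZ/4$, and in fact for every abelian $2$-group which is not elementary abelian
(Theorem \ref{counter}). The source of $\gamma_G$ is effective, whereas the finite
approximations to its target carry a compatible family of nonzero classes in the slice $s_{-1}$.
This family is a motivic form of the generator of $H^1(\bZ/4,\bF_2)$, whose square is zero.
To detect it we use a map from the work of Burklund, Hahn and Senger \cite{bhs} and the
modular fixed points studied by Balmer and Gallauer \cite{bg}.

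\vskip.4cm

We do not decide the conjecture for non-abelian groups over algebraically closed fields.

\section{Preliminaries}

Base schemes are assumed to be Noetherian, separated and finite dimensional.
We treat $\SH(S)$ as a stable $\infty$-category with unit $\one$. We put
$E\{r\}=\Sigma^{r,r}E$, and write $DE$ for the dual of $E$ and $\Gamma(S,E)$ for the spectrum of maps
$\one \to E$. The effective covers and slices are $f_q$ and $s_q$, and $E_{<q}$ is the cofiber of
$f_qE \to E$. The subcategory $\SH(S)_{\ge c}$ is generated under colimits and extensions by the
$\Sigma^{p,q}\Sigma^\infty_+ X$ with $X$ smooth and $p-q \ge c$. It is preserved by base change.

We fix a prime $\ell$. A map becomes an isomorphism after $(\ell,\eta)$-completion if and only
if it is an isomorphism modulo $(\ell,\eta)$.

\begin{lemma}
\label{conn}
For $E \in \SH(S)_{\ge c}$ the spectrum $\Gamma(S,E)$ is $(c-\dim S)$-connective.
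\end{lemma}

\begin{proof}
This is well known, compare \cite[\S 3]{ss}. We may assume $c=0$ and $E=\Sigma^\infty_+Y\{r\}$.
Then $\Gamma(S,E)$ is a filtered colimit of spectra of maps $\bG_m^{\wedge m} \to F$, where
$F$ is the motivic localization of a connective presheaf of spectra. Such a spectrum is a
retract of $\Sigma^m F((\bP^1_S)^m)$, and $F(X)$ is $(-\dim X)$-connective for smooth $X$ by
\cite[Lemma 4.3.1]{morel}.
\end{proof}

Let $\MZ$ be the motivic cohomology spectrum of \cite{spitzweck.em}, pulled back from
$\Spec(\bZ)$, and let $H=\MZ/\ell$. If $\ell$ is invertible on $S$, then
\begin{equation}
\label{bounded}
\text{$\Gamma(S,H\{j\})$ is zero for $j<0$ and is bounded for every $j$.}
\end{equation}
Indeed by \cite[Theorem 1.1 and \S 1.2]{bem} the spectrum $\MZ$ is the zeroth slice of the sphere
over every base, and $H$ represents $L_{\mathrm{cdh}}\tau^{\le j}R\Gamma_{\text{\'et}}(-,\mu_\ell^{\otimes j})$
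in weight $j \ge 0$. For $S$ essentially smooth over a Dedekind domain (\ref{bounded}) is
already contained in \cite{spitzweck.em}.

Let $G$ be a finite group whose order is invertible on $S$, and let
$(-)^G \colon \SH^G(S) \to \SH(S)$ be the fixed point functor. A virtual representation
$\alpha$ has a Thom spectrum $T^\alpha$. A representation $W$ has an Euler map
$a_W \colon \one \to T^W$, and we put $T^{\infty W}=\colim_n T^{nW}$. We denote by $V$ the reduced
regular representation, by $EG$ the geometric universal free $G$-space, and by $BG$ its quotient.
We use the following facts from \cite{gh}; for (E1) see also \cite{kr}.
\begin{itemize}
\item[(E1)] For a $G$-scheme $X$ the category $\SH^G(X)$ depends only on the stack $[X/G]$.
In particular $\underline{\mathrm{Hom}}(EG_+,\one)^G \cong D(BG_+)$. The map $\gamma_G$ is
induced by $EG_+ \to \one$.
\item[(E2)] $\one^G \cong \bigoplus B(N_G(K)/K)_+$, the sum being over the conjugacy classes of
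subgroups $K$.
\item[(E3)] $(EG_+ \wedge T^\alpha)^G$ is the Thom spectrum $BG^\alpha$.
\item[(E4)] For a normal subgroup $N$ we have
$(T^{\infty (V/V^N)} \wedge T^\alpha)^G \cong (T^{\alpha^N})^{G/N}$.
\item[(E5)] Suppose that only the trivial subgroup has nonzero fixed vectors in each of
$W_1,\ldots,W_m$. Then $EG_+$ is the total fiber of the cube
$I \mapsto \bigwedge_{i \in I}T^{\infty W_i}$, $I \subset \{1,\ldots,m\}$.
\end{itemize}
The isomorphisms (E3) and (E4) are compatible with Euler maps and base change.
Statement (E5) holds because the fiber of $a_{\infty W}\colon \one \to T^{\infty W}$ is the universal space of the
family $\{K \mid W^K \neq 0\}$, and products of universal spaces correspond to intersections
of families.

\section{Slices of cellular spectra}
\label{slices}

In this section $B$ is the spectrum of $\bR$, of $\bC$, or of $\bZ[1/\ell,\zeta]$ for a root of
unity $\zeta$. Spectra over $B$ are localized at $\ell$. Let $L_*$ be the Lazard ring.
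The Hopkins-Morel isomorphism gives
$$s_0\one \cong \MZ, \qquad s_q\MGL \cong \Sigma^{2q,q}\MZ \otimes L_q, \qquad f_q\MGL \in \SH(B)_{\ge q},$$
see \cite[Theorem 3.1 and the proof of Corollary 5.9]{spitzweck.mixed}, and
\cite{hoyois.hm} for fields. Slices are functorially $\MZ$-modules \cite{grso}.

Let $\mathrm{Cell}_{\ge c}$ be generated under colimits and extensions by the cells $\Sigma^{p,q}\one$ with
$p-q \ge c$. We say that $E$ is \emph{of finite type} if for every $c$ there is a map from a finite
cell complex to $E$ whose cofiber is built from cells with $p-q \ge c$ and $q \ge c$.
This class is stable under shifts, twists, cofibers and smash products. It contains $\MGL$: the
Schubert cells give $\MGL$ a cell structure with finitely many cells $\Sigma^{2i,i}\one$ for each
$i \ge 0$, and the cells with $i \le 1$ form $\one/\eta$, see \cite[\S 3]{hoyois.hm}.

The results of this section are close to \cite[\S\S 2, 3]{rso}. We prove them in the form we need.

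\begin{lemma}
\label{sphere}
The $\MZ$-module $s_q\one$ lies in the thick subcategory generated by $\MZ\{q\}$.
Moreover $f_q(\mathrm{Cell}_{\ge c}) \subset \SH(B)_{\ge c}$.
\end{lemma}

\begin{proof}
The fiber $\overline{M}$ of $\one \to \MGL$ is built from cells $\Sigma^{2i-1,i}\one$ with $i \ge 1$.
So $\overline{M}^{\wedge s}$ is $s$-effective and lies in $\SH(B)_{\ge 0}$. The cofiber of
$\overline{M}^{\wedge (s+1)} \to \overline{M}^{\wedge s}$ is a sum of spectra $\Sigma^{2i-s,i}\MGL$
with $i \ge s$, finitely many for each $i$. These triangles for $s \le q$ give the first claim,
and they show $f_q\one \in \SH(B)_{\ge 0}$. The second claim follows since $f_q$ commutes with colimits.
\end{proof}

We put $K_q(E)=\Gamma(B,s_q(E)\{-q\})$, a complex of $\bZ_{(\ell)}$-modules.

\begin{corollary}
\label{constant}
Let $E$ be of finite type. Then $s_qE=0$ for $q \ll 0$, the complex $K_q(E)$ is perfect, and
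$s_qE \cong K_q(E) \otimes \MZ\{q\}$ naturally in $E$. Base change to $\bC$ does not change $K_q(E)$.
\end{corollary}

\begin{proof}
Only finitely many cells contribute to $s_qE$, and $\Gamma(B,\MZ)=\bZ_{(\ell)}$. This gives the first
sentence. The spectrum $E_{<q}$ is a finite extension of shifts of the $\MZ\{j\}$ with $j<q$, so its
base change is annihilated by $f_q$. Hence the slice filtration of $E$ commutes with base change to $\bC$.
\end{proof}

\begin{proposition}
\label{complete}
Let $E$ be of finite type and $c \in \bZ$. Then $f_q(E/\eta) \in \SH(B)_{\ge c}$ for $q \gg 0$.
\end{proposition}

\begin{proof}
Let $\caC_c$ be the class of all $F$ with $f_qF \in \SH(B)_{\ge c}$ for $q \gg 0$. It is closed under
extensions, retracts and the twists $\{j\}$. If $E$ is a finite cell complex, then
$\MGL \wedge E \in \caC_c$ for all $c$. By Lemma \ref{sphere} the same holds if $E$ is of finite type.

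Put $C=\one/\eta$. We show by induction on $c \ge 0$ that $C \wedge E \in \caC_c$ for all
$E \in \mathrm{Cell}_{\ge 0}$ of finite type. This suffices, and the case $c=0$ is Lemma \ref{sphere}.
The fiber $N$ of $C \to \MGL$ is of finite type and lies in $\mathrm{Cell}_{\ge 1}$. So by induction
the outer terms of
$$C \wedge N \wedge E \to C \wedge C \wedge E \to C \wedge \MGL \wedge E$$
lie in $\caC_{c+1}$, and hence so does the middle term. As $\eta^2$ is zero on $C$, the spectrum $C$ is a
retract of $C/\eta^2$, which is an extension of $C \wedge C$ and $C \wedge C\{1\}$.
Thus $C \wedge E \in \caC_{c+1}$.
\end{proof}

\section{Localized cohomology of elementary abelian groups}
\label{algebra}

Let $\caA$ be the graded dual of the Hopf algebra
$\bF_\ell[\xi_1,\xi_2,\ldots] \otimes \Lambda(\tau_0,\tau_1,\ldots)$ with Milnor's coproduct.
For odd $\ell$ this is the Steenrod algebra. For every $\ell$ it is the motivic Steenrod algebra
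over $\bC$ modulo $\tau \in H^{0,1}(\bC)$, see \cite{voevodsky,hko}. Put
$$M_r=\Lambda(u_1,\ldots,u_r) \otimes \bF_\ell[v_1,\ldots,v_r][e^{-1}],$$
where $e$ is the product of all nonzero linear forms in the $v_i$. The algebra $\caA$ acts on $M_r$ through
the substitutions
\begin{equation}
\label{subst}
v \mapsto v+\sum_{i \ge 1} \xi_iv^{\ell^i}, \qquad u \mapsto u+\sum_{i \ge 0} \tau_iv^{\ell^i}.
\end{equation}
Let $Q_r=\bF_\ell \otimes_\caA M_r$ be the module of coinvariants.

We first take $\ell=2$, where all these algebras are commutative. The spectrum $\bG$ of the dual of $\caA$
is the group scheme of substitutions (\ref{subst}) in coordinates $v,u$ with $u^2=0$.
For an $\bF_2$-algebra $R$ let $F_n$ be the $R$-module spanned by $u,v,v^2,v^4,\ldots,v^{2^n}$, and let
$\bG_n(R)$ be the group of those $g$ with $g^*F_n \subset F_n$. This finite subgroup scheme is given by
$\xi_i^{2^{n+1-i}}=0$ for $i \le n$ and $\xi_i=\tau_i=0$ for $i>n$. It acts on $X=\Spec(M_r)$, and
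$$\Tor^\caA_*(\bF_2,M_r)=\colim_n H_*(\bG_n,M_r).$$

An $R$-point $x$ of $X$ consists of $r$ pairs $x_i=(v_i,u_i)$. The Moore matrix
$(v_i^{2^j})_{1 \le i \le r, \, 0 \le j<r}$ is invertible. So there is a unique $\delta_x \in \bG(R)$ of the form
$$\delta_x(v,u)=(\Delta(v),\,u+\Theta(v)), \qquad \deg \Delta \le 2^r, \quad \deg \Theta \le 2^{r-1},$$
which sends every $x_i$ to zero. The coefficient of $v^{2^r}$ in $\Delta$ is a unit. Division by $\Delta$
shows that for $n \ge r$ the elements of $F_n$ which vanish at all $x_i$ form the submodule $\delta_x^*F_{n-r}$.

\begin{lemma}
\label{cocycle}
Let $n \ge r$, $g \in \bG_n(R)$ and $x \in X(R)$. Then $c(g,x)=\delta_{gx}\,g\,\delta_x^{-1}$ lies in
$\bG_{n-r}(R)$. The map $g \mapsto c(g,x)$ is a bijection from the stabilizer of $x$ to $\bG_{n-r}(R)$.
\end{lemma}

\begin{proof}
By the description just given, $g^*$ maps $\delta_{gx}^*F_{n-r}$ into $\delta_x^*F_{n-r}$. This is the first claim.
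Injectivity on the stabilizer is clear. Let $\kappa \in \bG_{n-r}(R)$ be given by
$\kappa^*v=v+\varphi(v)$ and $\kappa^*u=u+\psi(v)$, and put $g=\delta_x^{-1}\kappa\delta_x \in \bG(R)$.
Writing $g^*v=v+\varepsilon$ we find
$$\Delta(\varepsilon)=\varphi(\Delta(v)), \qquad g^*u=u+\psi(\Delta(v))+\Theta(\varepsilon).$$
All powers $\varphi^{2^k}$ lie in $F_{n-r}$, and they vanish for $k \ge n-r$. The inverse of $\Delta$ is an
additive power series, so all $\varepsilon^{2^k}$ lie in $\delta_x^*F_{n-r}$. Therefore
$g^*\lambda-\lambda \in \delta_x^*F_{n-r}$ for every $\lambda \in F_n$. Thus $g \in \bG_n(R)$ and $gx=x$.
\end{proof}

\begin{proposition}
\label{tor}
For every prime $\ell$ the vector space $Q_r$ has dimension $\ell^{r(r-1)/2}$, and
$M_r \to Q_r$ induces an isomorphism on $\Tor_*^\caA(\bF_\ell,-)$.
\end{proposition}

\begin{proof}
For odd $\ell$ this is \cite[Theorem 1.1]{agm}. Let $\ell=2$.
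The element of $\caA$ dual to $\tau_j$ acts as the derivation $\sum_i v_i^{2^j}\partial/\partial u_i$.
As the Moore matrix is invertible, the coinvariants under these operators are
$\bF_2[v_1,\ldots,v_r][e^{-1}] \cdot u_1 \cdots u_r$. The remaining action is, with degrees doubled,
that of the classical mod $2$ Steenrod algebra on $H^*((\bZ/2)^r,\bF_2)[e^{-1}]$.
So \cite[Theorem 1.1]{agm} again gives the dimension of $Q_r$.

Put $J=\bG_n$, $K=\bG_{n-r}$ and $Z=X \times K$. Let $J$ act on $Z$ by
$g(x,\kappa)=(gx,c(g,x)\kappa)$, and let $K$ act by right translation. By Lemma \ref{cocycle} the action of $J$
is free and $K$ acts trivially on the affine scheme $Y=Z/J$. Hence $[X/J] \cong Y \times [\ast/K]$,
the second projection being given by $c$. Equivariant modules on an affine torsor under a finite
unipotent group scheme are projective representations, so they have no higher homology and their coinvariants
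are naturally isomorphic to their invariants. For a quasi-coherent sheaf $\mathcal F$ on $[X/J]$ this gives
natural isomorphisms
$$H_*(J,\mathcal F(X)) \cong H_*(J \times K,\mathcal F(Z)) \cong H_*(K,\mathcal F(Y)).$$
By naturality they respect cap products with classes in $H^*([X/J],\caO)$. Taking $\mathcal F=\caO$ we get an isomorphism
$$\theta_n \colon H_i(J,M_r) \to H_i(K,\bF_2) \otimes H_0(J,M_r),$$
characterized by $\langle y,\theta_n(z) \rangle=c^*y \cap z$ for $y \in H^i(K,\bF_2)$.
This formula shows that the $\theta_n$ are compatible. Their colimit is an isomorphism
$$\theta \colon \Tor_i^\caA(\bF_2,M_r) \to \Tor_i^\caA(\bF_2,\bF_2) \otimes Q_r.$$
The map induced by $M_r \to Q_r$ is characterized by the same formula for $y \in H^i(\bG,\bF_2)$, with $c$
replaced by the inclusion $J \subset \bG$. But $\delta \colon X \to \bG$ makes these two cocycles cohomologous.
So they induce the same map on cohomology, and the map in question is $\theta$.
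\end{proof}

\section{Limits of cellular spectra}

Let $B=\Spec(\bZ[1/\ell,\zeta])$, and fix a complex point of $B$. We say that a spectrum $X$ of finite type
has \emph{free homology} if $H \wedge X$ is, over $\bC$, a sum of $H$-modules $\Sigma^{p,q}H$. We then write
$\overline{H}^{**}(X)$ for the cohomology of $X$ over $\bC$ modulo $\tau$. This is an $\caA$-module.

In this section we consider a spectrum $P$, an inverse system $(X_n)$ and compatible maps $P \to X_n$ over $B$.
We make the following assumption.
\begin{itemize}
\item[($*$)] $P$ and the $X_n$ are of finite type with free homology, and the map
$\colim_n\overline{H}^{**}(X_n) \to \overline{H}^{**}(P)$ induces an isomorphism on $\Tor_*^\caA(\bF_\ell,-)$.
\end{itemize}
Let $C_n$ be the cofiber of $P \to X_n$.

\begin{lemma}
\label{prozero}
For all $a$ and $q$ the inverse system $\pi_a(K_q(C_n)/\ell)$ is pro-zero.
\end{lemma}

\begin{proof}
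By Corollary \ref{constant} we can work over $\bC$, and the groups are finite. So it suffices to show that
$K_q(P)/\ell \to \holim_n K_q(X_n)/\ell$ is an isomorphism.

Let $X$ be $P$ or one of the $X_n$, and let $I$ be the fiber of $\one \to H$. Since $I$ is effective, we have
$s_q(I^{\wedge s} \wedge X/\ell)=s_q(I^{\wedge s} \wedge X_{<q+1}/\ell)$. The spectrum $X_{<q+1}/\ell$ is a
finite extension of $H$-modules, so this tower is pro-zero in $s$. Hence
$$K_q(X)/\ell \cong \Tot\, K_q(H^{\wedge (\bullet+1)} \wedge X)/\ell.$$
If $M$ is a sum of spectra $\Sigma^{p,j}H$, then the homotopy of $K_q(M)$ is naturally the weight $q$ part of
$\pi_{**}(M)/\tau$. So $\pi_*K_q(H^{\wedge (\bullet+1)} \wedge X)$ is the weight $q$ part of the cobar
complex of $\overline{H}_{**}(X)$. It is finite in each cosimplicial degree, and dual to the bar complex of
$\overline{H}^{**}(X)$ over $\caA$. By ($*$) the map of cosimplicial spectra
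$$K_q(H^{\wedge (\bullet+1)} \wedge P) \to \holim_n K_q(H^{\wedge (\bullet+1)} \wedge X_n)$$
is thus an isomorphism on the $E_2$-pages of the Bousfield-Kan spectral sequences. It is therefore
an isomorphism on totalizations.
\end{proof}

\begin{proposition}
\label{criterion}
Assume {\rm ($*$)}. Then $\holim_n (C_n)_S/(\ell,\eta) \cong 0$ in $\SH(S)$ for every base scheme $S$ over $B$.
\end{proposition}

\begin{proof}
We may replace $S$ by a smooth affine $S$-scheme and twist the $C_n$. So it is enough to show
$\holim_n\Gamma(S,Y_n/\ell)=0$, where $Y_n=C_n/\eta$. We form the slice tower of $Y_n$ over $B$ and pull it back to $S$.

By Corollary \ref{constant} we have
$$\Gamma(S,s_q(Y_n)/\ell) \cong K_q(Y_n) \otimes \Gamma(S,H\{q\}).$$
This is zero for $q<0$ by (\ref{bounded}). For any $q$ its homotopy groups are pro-zero in $n$.
Indeed the second factor is a bounded complex of $\bF_\ell$-vector spaces, and Lemma \ref{prozero}
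applies to $K_q(C_n)$ and $K_{q-1}(C_n)$. It follows that $\holim_n\Gamma(S,(Y_n)_{<q}/\ell)=0$ for every $q$.

On the other hand, for fixed $n$ the connectivity of $\Gamma(S,f_q(Y_n)/\ell)$ tends to infinity with $q$,
by Proposition \ref{complete} and Lemma \ref{conn}. Hence
$$\holim_n\Gamma(S,Y_n/\ell) \cong \holim_q\holim_n\Gamma(S,(Y_n)_{<q}/\ell) \cong 0. \qedhere$$
\end{proof}

\section{The Segal conjecture for abelian groups}

Let $G$ be a finite abelian $\ell$-group annihilated by $d=\ell^s$. Let $\zeta$ be a primitive $d$-th root of
unity and $B=\Spec(\bZ[1/\ell,\zeta])$. Over $B$ the group $G$ is a product of groups $\mu_m$, and $V$ is the sum
of the nontrivial characters. Representations are understood to be sums of characters. For a base scheme $S$
over $B$, a virtual representation $\alpha$ and a representation $W$ we put
$$\Omega_G(S,\alpha,W)=\holim_n\Gamma\bigl(S,(T^{\alpha-nW})^G/(\ell,\eta)\bigr),$$
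the transition maps being given by $a_W$.

\begin{lemma}
\label{gerbe}
Let $\chi$ be a nontrivial character with kernel $K$. There is an exact triangle
$$\Omega_G(S,\alpha-\chi,W) \overset{a_\chi}{\longrightarrow} \Omega_G(S,\alpha,W) \to
\Omega_K(\bG_{m,S},\alpha,W).$$
\end{lemma}

\begin{proof}
The fiber of $a_\chi$ is $U_+$, where $U=\bG_m$ with $G$ acting through $\chi$. Let $m$ be the order of $\chi$,
and choose $g \in G$ with $\chi(g)=\zeta^{d/m}$. The map $K \times \mu_d \to G$ sending $\zeta$ to $g$ is
surjective. Let $K \times \mu_d$ act on $\bG_m$ through $\mu_d$. The kernel of the surjection acts freely
with quotient $U$, and $\mu_d$ acts freely with quotient $\bG_m$. Hence $[U/G] \cong [\bG_m/K]$, where $K$ acts
trivially. Under this isomorphism a character of $G$ becomes its restriction to $K$, tensored with a trivial
line bundle on $\bG_m$. The claim follows from (E1).
\end{proof}

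Assume $G \neq 1$, and let $N_1,\ldots,N_m$ be its subgroups of order $\ell$. For $I \subset \{1,\ldots,m\}$ let
$N_I$ be generated by the $N_i$ with $i \in I$. Consider the cube
$$Z_n(I)=(T^{\infty(V/V^{N_I})} \wedge T^{-nV})^G \cong (T^{-nV^{N_I}})^{G/N_I},$$
where we used (E4). By (E5) and (E3) its total fiber is $X_n=BG^{-nV}$. If $N_I=G$, then $Z_n(I)=\one$ for all
$n$. Replacing all other vertices by zero we obtain a cube which maps to $Z_n$. Its total fiber $P$ comes with
compatible maps $P \to X_n$.

\begin{lemma}
\label{star}
The maps $P \to X_n$ satisfy {\rm ($*$)}.
\end{lemma}

\begin{proof}
The space $B\mu_m$ is the complement of the zero section of $\caO(m)$ on $\bP^\infty$. So $X_n$ is the total fiber
of a cube of Thom spectra over a product of copies of $\bP^\infty$, and it is of finite type. The maps in this
cube are zero on $H$-homology, so $X_n$ has free homology. By the Thom isomorphism,
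$\colim_n\overline{H}^{**}(X_n)$ is obtained from $\overline{H}^{**}(BG)$ by inverting the Euler class of $V$.

Suppose $G$ is not elementary abelian. Then $P=0$, since no $N_I$ equals $G$. Some nontrivial character is an
$\ell$-th power, so the Euler class of $V$ is zero modulo $\ell$. Thus both sides in ($*$) vanish.

Now let $G$ be elementary abelian of rank $r$. Then $\colim_n\overline{H}^{**}(X_n)=M_r$ by \cite{voevodsky}.
The sets $I$ with $N_I \neq G$ form a simplicial complex which is homotopy equivalent to the Tits building of $G$.
By the Solomon-Tits theorem this is a wedge of $\ell^{r(r-1)/2}$ spheres of dimension $r-2$. So $P$ is a sum of
$\ell^{r(r-1)/2}$ copies of $\Sigma^{-r,0}\one$. By Proposition \ref{tor} it suffices to show that
$M_r \to \overline{H}^{**}(P)$ is surjective. The homology of $X_n$ has a basis in bidegrees $(2j-k,j)$ with
$0 \le k \le r$, so it contains no nonzero multiple of $\tau$ in bidegree $(-r,0)$. It is therefore enough to show that
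$$H_{-r,0}(P) \to \lim\nolimits_n H_{-r,0}(X_n)$$
is injective over $\bC$.

We apply the equivariant Betti realization $\mathrm{Re}$ of \cite{hvo}. It commutes with inflation, so there is a
natural map $\mathrm{Re}(Y^G) \to (\mathrm{Re}\,Y)^G$. This maps $\mathrm{Re}\,Z_n$ to the analogous cube in topology,
by the identity on the vertices with $N_I=G$. Hence it suffices to prove injectivity for the topological map
$P^{\mathrm{top}} \to X_n^{\mathrm{top}}$. By the Segal conjecture for the groups $G/N_I$, the vertices with
$N_I \neq G$ have trivial $\ell$-complete limit, see \cite{carlsson,cmp}. So
$P^{\mathrm{top}} \to \holim_n X_n^{\mathrm{top}}$ is an $\ell$-adic equivalence. By \cite[Theorem 1.1]{agm} the
inverse limit of the Adams spectral sequences of the $X_n^{\mathrm{top}}$ has the $E_2$-page of a wedge of
$(-r)$-spheres. So the Hurewicz map from $\pi_{-r}/\ell$ of the completed limit to
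$\lim_nH_{-r}(X_n^{\mathrm{top}},\bF_\ell)$ is injective, as required.
\end{proof}

\begin{proposition}
\label{vanish}
We have $\Omega_G(S,\alpha,W)=0$ for all $S$, all $\alpha$ and all $W \neq 0$.
\end{proposition}

\begin{proof}
If $W^G \neq 0$, then $a_W$ is zero and the claim is clear. This covers the case $G=1$. We assume $W^G=0$ and use
induction on the order of $G$.

By Lemma \ref{gerbe} the Euler map of every nontrivial character induces an isomorphism on the
$\Omega_G(S,-,W)$. Therefore
$$\Omega_G(S,\alpha,W) \cong \holim_k\Omega_G(S,\alpha-kV,W) \cong \Omega_G(S,\alpha^G,V),$$
where the second isomorphism holds by cofinality. Here $\alpha^G$ only contributes a shift and a twist.

The cofiber $C_n$ of $P \to X_n$ is the total fiber of the cube obtained from $Z_n$ by replacing the vertices with
$N_I=G$ by zero. Apply $\holim_n\Gamma(S,T^{\alpha^G} \wedge -/(\ell,\eta))$ to this cube. At a vertex with $N_I \neq G$
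we get $\Omega_{G/N_I}(S,\alpha^G,V^{N_I})$, which is zero by induction unless $I$ is empty. So
$$\Omega_G(S,\alpha^G,V) \cong \holim_n\Gamma(S,T^{\alpha^G} \wedge C_n/(\ell,\eta)).$$
This vanishes by Lemma \ref{star} and Proposition \ref{criterion}.
\end{proof}

\begin{theorem}
\label{main}
Let $G$ be a finite abelian $\ell$-group of exponent $d$, and let $S$ be a base scheme over $\bZ[1/\ell,\zeta_d]$.
Then $\gamma_G \colon \one^G \to D(BG_+)$ becomes an isomorphism in $\SH(S)$ after $(\ell,\eta)$-completion.
\end{theorem}

\begin{proof}
Apply (E5) to characters whose kernels have trivial intersection. This shows that the cofiber of $EG_+ \to \one$ is a
finite extension of shifts of spectra $T^{\infty W}$ with $W \neq 0$. Proposition \ref{vanish}, applied to all smooth
affine $S$-schemes and all trivial $\alpha$, says that $\underline{\mathrm{Hom}}(T^{\infty W},\one)^G/(\ell,\eta)$ is zero.
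\end{proof}

\begin{corollary}
\label{transfer}
The conclusion of Theorem \ref{main} also holds if $S$ has a finite \'etale cover of degree prime to $\ell$ which lies
over $\bZ[1/\ell,\zeta_d]$. In particular it holds for elementary abelian $\ell$-groups over every base scheme on which
$\ell$ is invertible.
\end{corollary}

\begin{proof}
Let $S'$ be the cover. The cofiber of $\gamma_G/(\ell,\eta)$ is annihilated by smashing with $S'_+$. So it suffices to see
that the composite $\one \to S'_+ \to \one$ of transfer and projection is invertible on $\one/(\ell,\eta)$. This can be checked on
the points of $S$. There the composite is a trace form, which differs from its rank by a multiple of $\eta$.
\end{proof}

\section{Cyclic groups over the real numbers}

In this section the base is $\Spec(\bR)$ and $\ell=2$. Let $\CC=\Sigma^\infty_+\Spec(\bC)$, and let $S^\sigma$ be the
cofiber of $\CC \to \one$. We have $\Gamma(\bR,\CC \wedge X)=\Gamma(\bC,X)$. The slice filtration commutes with
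induction from $\bC$, since induction is both left and right adjoint to base change.
We call a spectrum \emph{finite Artin-Tate} if it lies in the thick subcategory generated by the $\one\{j\}$ and $\CC\{j\}$.
We let $\mathrm{AT}_{n}$ be the localizing subcategory generated by those with $j \ge n$.

The following map is a variant of one used in \cite{bhs}.

\begin{lemma}
\label{ta}
There is a map $t \colon S^\sigma \to \one\{1\}^\wedge_2$ such that
$$t \colon \Gamma(k,S^\sigma \wedge H\{j-1\}) \to \Gamma(k,H\{j\})$$
is an isomorphism for $j \ge 1$ and $k=\bR,\bC$.
\end{lemma}

\begin{proof}
Since $K_1^{MW}(\bC)=\bC^\times$ is divisible, the map $\rho=[-1] \colon \one \to \one\{1\}^\wedge_2$ is zero on $\CC$.
Let $t$ be an extension of $\rho$ to $S^\sigma$. Its class in $\widetilde{H}^{1,1}(S^\sigma)$ is the $\mu_2$-torsor of square
roots of $-1$ together with a trivialization over $\bC$. Conjugation exchanges the two trivializations, so the base change of
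this class to $\bC$ is $\tau$. This proves the claim for $k=\bC$.

The homotopy of $\Gamma(\bR,H\{j\})$ has the basis $\rho^a\tau^{j-a}$, $0 \le a \le j$, and the transfer from $\bC$ is zero.
So the source of $t$ has the basis $\rho^a\tau^{j-1-a}$, on which $t$ is multiplication by $\rho$, together with one class in
degree $j$. That class is nonzero over $\bC$, hence maps to $\tau^j$.
\end{proof}

Let $\Psi(X)$ be the cofiber of $t \colon \Gamma(\bR,S^\sigma \wedge X\{-1\}/2) \to \Gamma(\bR,X/2)$.
The functor $\Psi$ commutes with limits and colimits.

\begin{lemma}
\label{psi}
For finite Artin-Tate spectra $X$ there is a natural isomorphism $\Psi(X/\eta) \cong \Gamma(\bR,s_0(X/\eta)/2)$.
In particular $\Psi(X/\eta)=0$ for $X \in \mathrm{AT}_1$.
\end{lemma}

\begin{proof}
By section \ref{slices} the slice $s_q(X/\eta)$ lies in the thick subcategory generated by $\MZ\{q\}$ and
$\CC \wedge \MZ\{q\}$, it is zero for $q \ll 0$, and the connectivity of $f_q(X/\eta)$ tends to infinity.
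The functor $\Psi$ annihilates $s_q(X/\eta)$ for $q>0$ by Lemma \ref{ta}, and for $q<0$ by (\ref{bounded}).
So the maps $X/\eta \leftarrow f_0(X/\eta) \to s_0(X/\eta)$ induce isomorphisms on $\Psi$.
For $s_0(X/\eta)$ the source of $t$ is zero.
\end{proof}

We identify $\MZ$-modules with motives \cite{ro}. Let $\kappa$ be the complex of Artin motives
$$\bZ \overset{\mathrm{tr}}{\longrightarrow} \bZ[\Spec\,\bC] \overset{1-\mathrm{conj}}{\longrightarrow}
\bZ[\Spec\,\bC] \longrightarrow \bZ$$
in homological degrees $3,\ldots,0$. It is contractible over $\bC$, and $\Gamma(\bR,\kappa)=\bF_2$. We put
$$A_w(X)=\Gamma(\bR,\kappa \otimes \Sigma^{-2w,-w}s_wX).$$
These functors are exact and annihilate spectra induced from $\bC$. Moreover $A_0(\one)=\bF_2$ and $A_w(\MGL)=L_w/2$.

For a smooth variety $U$ let $A(U)=\bigoplus_w A_w(\MGL \wedge D(U_+))$. Its homotopy groups are modules over
$\MGL^{2*,*}(U)$, and there is a unit $1 \in \pi_0A(U)$. The theory $A$ has Gysin triangles and a projective bundle formula,
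and it vanishes on varieties which admit a map to $\Spec(\bC)$. Transfers from $U_\bC$ act as zero on it.

Let $R_n=\Res_{\bC/\bR}\bP^n$, and let $W_k$ be the rank $2$ bundle $\Res_{\bC/\bR}\caO(k)$ on $R_n$. Put $c=c_2(W_1)$.
Define the power series $\nu$ over $L_*/2$ by $[2](x) \equiv \nu(x^2)$ modulo $2$, where $[k](x)$ denotes the $k$-series of the
universal formal group law $F$. Then $\nu(c)=a_{11}c+\cdots$, and $a_{11}$ is a nonzero element of the domain $L_*/2$.

\begin{lemma}
\label{weil}
The spectrum $A(R_n)$ is concentrated in degree $0$, and $\pi_0A(R_n) \cong (L_*/2)[c]/(c^{n+1})$, generated by the unit.
The class $c_1(\det W_1)$ acts as $\nu(c)$. For even $k$ the class $c_1(W_k)$ acts as zero, and $c_2(W_k)$ acts as a multiple of $\nu(c)$.
\end{lemma}

\begin{proof}
The complement of $R_{n-1}$ in $R_n$ is the union of the open subset $\Res_{\bC/\bR}\bA^n \cong \bA^{2n}$ and the closed subset
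$(\bA^n \times \bP^{n-1})_\bC$. So its $A$-theory is $L_*/2$, generated by the unit. The subvariety $R_{n-1}$ is the zero locus of a
section of $W_1$. By induction the Gysin triangle shows that $1,c,\ldots,c^n$ is a basis over $L_*/2$.

We also see that $R_n$ is stratified by affine spaces over $\bR$ and $\bC$. The resulting filtration of $\MGL \wedge D(R_{n+})$ splits,
because $\MGL^{2*+1,*}$ vanishes on $\Spec(\bR)$ and $\Spec(\bC)$, see \cite{hoyois.hm}. Hence the restriction map
$$\MGL^{2*,*}(R_n) \to \MGL^{2*,*}((\bP^n \times \bP^n)_\bC)=L_*[x,y]/(x^{n+1},y^{n+1})$$
is injective. It sends $c$ to $xy$, so $c^{n+1}=0$. It sends both $c_1(W_1)$ and the transfer of $x$ to $x+y$. Thus $c_1(W_1)$ acts as zero.

The classes $c_1(\det W_1)$, $c_1(W_k)$ and $c_2(W_k)$ restrict to the symmetric series $F(x,y)$, $[k](x)+[k](y)$ and $[k](x)[k](y)$.
So they are the corresponding series in $c_1(W_1)$ and $c$. Modulo $2$ and $c_1(W_1)$ these are computed by putting $y=x$ and $c=x^2$.
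We get $\nu(c)$, $0$ and $[k](x)^2$. For even $k$ the series $[k](x)$ is a series in $[2](x)$ without constant term.
\end{proof}

Let $C$ be the constant cyclic group of order $2k$, where $k$ is a power of $2$. We embed it in the torus
$\mathbb T=\Res_{\bC/\bR}\bG_m$ by means of $\mathbb T(\bR)=\bC^\times$. The varieties
$$B_n=\Res_{\bC/\bR}(\bA^{n+1} \setminus 0)/C$$
have colimit $BC$. Let $\mathbb T$ act on $\bG_m$ by the norm and on the plane $\Res_{\bC/\bR}\bA^1$ by the $k$-th power.
The induced action on the projective line fixes two conjugate points. Over $\bC$ the orbit map to the product of $\bG_m$ and the complement
of these points is $(a,b) \mapsto (ab,(a/b)^k)$. It is surjective with kernel $C$. We conclude that $B_n$ is obtained from $\bP(W_k)$ over
$R_n$ in two steps. First remove a divisor isomorphic to $(R_n)_\bC$, then pass to the complement of the zero section of $\det W_1$.

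The variety $\bP(W_k)$ and this divisor are stratified by affine spaces over $\bR$ and $\bC$, on which vector bundles are trivial. By homotopy
purity $B_{n+}$ is finite Artin-Tate and lies in $\mathrm{AT}_0$. Let $h \in \MGL^{2,1}(B_n)$ be the first Chern class of the tautological line
bundle of $\bP(W_k)$.

\begin{lemma}
\label{cyclic}
Let $k$ be even. Then
$$\pi_0A(B_n) \cong (L_*/2)[c,h]/(c^{n+1},\nu(c),h^2).$$
The only other nonzero homotopy group is $\pi_1$, and $\pi_1A(B_{n+1}) \to \pi_1A(B_n)$ is zero.
\end{lemma}

\begin{proof}
Removing the divisor does not change $A$. So by Lemma \ref{weil} the spectrum $A(B_n)$ is the cofiber of $\nu(c)$ on $A(\bP(W_k))$, which is free
over $(L_*/2)[c]/(c^{n+1})$ on $1$ and $h$. The relation $h^2=c_1(W_k)h-c_2(W_k)$ gives $h^2=0$ in the cokernel. The kernel consists of the
multiples of $c^n$, and these restrict to zero on $R_{n-1}$.
\end{proof}

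\begin{proposition}
\label{nonzero}
Let $C$ be a cyclic $2$-group of order at least $4$. Then $\Psi(Y\{1\} \wedge D(BC_+)/\eta) \neq 0$ for $Y=\one$ or for $Y=\CC$.
\end{proposition}

\begin{proof}
Put $D_n=D(B_{n+})/\eta$. The fiber of $\one \to \MGL$ is $1$-effective, so $A_{-1}(D_n)$ is the totalization of
$A_{-1}(\MGL^{\wedge(\bullet+1)} \wedge D_n)$. Therefore
$$\holim_nA_{-1}(D_n) \cong \Tot\,E^\bullet, \qquad E^s=\holim_nA_{-1}(\MGL^{\wedge(s+1)} \wedge D_n).$$
The $\MGL$-module $\MGL^{\wedge(s+1)}/\eta$ is a sum of modules $\Sigma^{2j,j}\MGL$, and $\MGL$ is one of the summands.
By Lemma \ref{cyclic} each $E^s$ is concentrated in degree $0$, and the classes $h \cdot 1$ define a nonzero element of $\pi_0E^0$.

The two images of $h$ in $(\MGL \wedge \MGL)^{2,1}(B_n)$ are the first Chern classes of one line bundle for two orientations. They differ by a
multiple of the image of $h^2$. Since $h^2 \cdot 1=0$, our element is equalized by the two coface maps. So $\holim_nA_{-1}(D_n)$ is nonzero.
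Its homotopy groups are annihilated by $2$, so it is also nonzero modulo $2$.

By the definition of $\kappa$, the spectrum $A_{-1}(D_n)/2$ is naturally a finite extension of shifts of the spectra
$\Gamma(\bR,s_0(Y\{1\} \wedge D_n)/2)$ with $Y=\one,\CC$. By Lemma \ref{psi} these are $\Psi(Y\{1\} \wedge D_n)$. One of the two limits must
be nonzero, and $\Psi$ commutes with limits.
\end{proof}

\begin{theorem}
\label{counter}
Let $G$ be a finite abelian $2$-group. Over $\bR$ the map $\gamma_G$ becomes an isomorphism after $(2,\eta)$-completion if and only if $G$ is
elementary abelian. In all other cases the completed map is not even an isomorphism on the bigraded homotopy groups over $\bR$.
\end{theorem}

\begin{proof}
For elementary abelian groups we apply Theorem \ref{main}. Otherwise $G$ has a cyclic direct factor $C$ of order at least $4$, and $D(BC_+)$ is a
retract of $D(BG_+)$. By Proposition \ref{nonzero} there is $Y \in \{\one,\CC\}$ with $\Psi(Y\{1\} \wedge D(BG_+)/\eta) \neq 0$.

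By (E2) the spectrum $\one^G$ is a sum of suspension spectra of products of classifying spaces of cyclic $2$-groups. So it lies in $\mathrm{AT}_0$, and
$\Psi(Y\{1\} \wedge \one^G/\eta)=0$ by Lemma \ref{psi}.

The functor $\Psi(Y\{1\} \wedge -/\eta)$ is a finite extension of shifts of the functors $\Gamma(k,-\{j\}/(2,\eta))$ with $k=\bR,\bC$. Hence one of these
does not take $\gamma_G$ to an isomorphism. By Theorem \ref{main} this cannot happen for $k=\bC$.
\end{proof}

\begin{remark}
Completing $\one^G$ further, for instance at the augmentation ideal of the Burnside ring, does not repair the statement. The objects annihilated by
$\Psi(Y\{1\} \wedge -/\eta)$ are closed under cofibers and limits.
\end{remark}

\end{document}
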